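\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OP}[1]{\operatorname{#1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Cont}{\OP{Cont}}
\newcommand{\Diff}{\OP{Diff}}
\newcommand{\Symp}{\OP{Symp}}
\newcommand{\Fr}{\OP{Fr}}
\newcommand{\id}{\OP{id}}
\renewcommand{\hat}{\widehat}

\begin{document}
\title{Universal mapping class groups of contact spheres and Liouville balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least seven, we construct a Stein fillable contact sphere whose contact mapping class group contains every finitely presented group. From dimension eleven on, the filling is a ball, and its group of symplectic automorphisms up to isotopy has the same property. We show that the finitely generated subgroups that occur are exactly the recursively presented ones. In particular, the contact isotopy problem on a fixed sphere is undecidable.
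\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to find out how complicated the mapping class groups attached to a Liouville domain can be. A Liouville domain $(W,\lambda)$ with contact boundary $(M,\xi)$ has three such groups. They are related by the exact sequence of Biran and Giroux (see \cite[Section~4.2]{Ulj})
\begin{equation}\label{eq:BG}
\pi_1\Cont(M,\xi)\xrightarrow{\Delta}\pi_0\Symp_c(W)\to\pi_0\Symp(\hat W,\lambda/d)\xrightarrow{\Theta}\pi_0\Cont(M,\xi).
\end{equation}
Here $\Symp(\hat W,\lambda/d)$ consists of the exact symplectomorphisms of the completion that preserve $\lambda$ near infinity. Uljarevi\'c \cite{Ulj} introduced Floer homology groups $HF(\phi,a)$ with a slope $a$, and used them to find elements of infinite order in the image of $\Delta$. We use the groups $HF(\id,a)$ at the other end of \eqref{eq:BG}. They show that the last two groups can be arbitrarily complicated, even when the smooth topology is trivial.

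We call a contactomorphism \textbf{formally trivial} if there is a smooth isotopy from the identity to it for which the induced loop of almost contact structures is contractible.

\begin{theorem}\label{thm:main}
For every $n\geqslant4$ there is a $2n$-dimensional Weinstein domain $W$, with boundary $M$ diffeomorphic to $\mathbb S^{2n-1}$, that has the following property. For every finitely presented group $H$ there is a homomorphism
\[\rho:H\to\pi_0\Symp(\hat W,\lambda/d)\]
such that $\Theta\circ\rho:H\to\pi_0\Cont(M,\xi)$ is injective and its image consists of formally trivial classes. If $n\geqslant6$, then $W$ can be chosen diffeomorphic to the ball.
\end{theorem}

The domain $W$ does not depend on $H$, and $(M,\xi)$ is Stein fillable by \cite{CE}. Recall that a finitely generated group is \textbf{recursively presented} if an algorithm can list all the relations between its generators. The next theorem says that the class of subgroups obtained in this way cannot be enlarged.

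\begin{theorem}\label{thm:class}
Let $(M,\xi)$ be as in Theorem~\ref{thm:main}. For a finitely generated group $H$, the following are equivalent.
\begin{enumerate}[(i)]
\item $H$ embeds in the contact mapping class group of some closed contact manifold.
\item $H$ is recursively presented.
\item $H$ embeds in the subgroup of formally trivial classes in $\pi_0\Cont(M,\xi)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:wild}
Let $(M,\xi)$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(a)]
\item There are finitely many contactomorphisms of $M$ such that no algorithm decides whether a given word in them is contact isotopic to the identity.
\item The group $\pi_0\Cont(M,\xi)$ contains $\mathbb Q$ and every finite group. It is not residually finite, and it violates the Tits alternative.
\item The fundamental group at $\xi$ of the space of contact structures on $\mathbb S^{2n-1}$ contains every finitely presented group.
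\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:any}
Every Liouville domain $V$ of dimension $2n\geqslant12$ has another Liouville structure, in the same homotopy class of almost symplectic structures, such that every finitely presented group embeds in the kernel of $\pi_0\Cont(\partial V)\to\pi_0\Diff(\partial V)$.
\end{corollary}

The smooth mapping class group of the sphere is finite \cite{Cerf,KM}, so none of this is visible to smooth topology. Large groups are known on the symplectic side of \eqref{eq:BG}. For example, braid groups occur \cite{KhS}, and $\pi_0\Symp_c(W)$ need not be finitely generated \cite{KS}. The study of $\Delta$ was continued in \cite{MU,CHK,Dro}. Less is known about contact mapping class groups. Giroux and Massot \cite{GM} computed them for Legendrian circle bundles over surfaces. Smoothly trivial classes of infinite order were found in all dimensions by Gironella \cite{Gir}, and on tight three-manifolds by Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM}. Lanzat and Zapolsky \cite{LZ} embedded braid groups in the compactly supported contact mapping class groups of certain open manifolds. We know of no earlier simply connected closed contact manifold whose mapping class group is known to have unsolvable word problem or to violate the Tits alternative.

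The closest earlier work is that of Seidel \cite[Section~6]{Sei} and McLean \cite{McL}. They kill the fundamental group of a Weinstein domain by subcritical handles, observe that symplectic homology still remembers it, and deduce that exotic structures cannot be recognized algorithmically. We take this idea from them. We also use the contractible Stein surface studied by Seidel and Smith \cite{SS}.

The new problem is to carry a group of automorphisms, with all its relations, through the handle attachments. We start from an action on a cotangent bundle and enlarge the acting group to a binate group in the sense of Berrick \cite{Ber}. For such a group, every obstruction to fixing a subcritical sphere vanishes. The resulting automorphisms have orbits in symplectic homology that span infinite-dimensional subspaces. This is impossible for an automorphism whose boundary map is contact isotopic to the identity, because it preserves the image of every $HF(\id,a)$.

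Our results have three limitations. They do not cover $\mathbb S^5$. The contact spheres are not the standard ones. Finally, they say nothing about universality of the compactly supported group $\pi_0\Symp_c(W)$; see Section~\ref{sec:questions}.

Section~2 describes the action of automorphisms on symplectic homology and its behaviour under handle attachment. Section~3 shows how to make a group action fix an isotropic sphere. Section~4 contains the proofs of Theorem~\ref{thm:main} and the two corollaries. In Section~5 we prove Theorem~\ref{thm:class} and list some questions.

\subsection{Notation and conventions}
Contact structures are co-oriented, and contactomorphisms preserve the co-orientation. The completion of a $2n$-dimensional Liouville domain $W$ is $\hat W=W\cup M\times[1,\infty)$. We abbreviate
\[\G(W):=\Symp(\hat W,\lambda/d)=\{\phi\in\Diff(\hat W)\mid \phi^\ast\lambda-\lambda=dF,\ F\text{ compactly supported}\}.\]
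Near infinity, every $\phi\in\G(W)$ is the homogeneous lift of a contactomorphism $\Theta(\phi)$ of $M$. Conversely, by cutting off homogeneous Hamiltonians, one lifts any contact isotopy of $M$ starting at the identity, or any smooth family of such isotopies, to $\G(W)$. See \cite[Section~4]{Ulj} for both facts.

For a compact set $Z\subset M$, we write $\G(W,Z)$ for the subgroup of those $\phi$ with $\Theta(\phi)=\id$ near $Z$. Homotopy groups are defined using smooth families. In a compact family, the supports of the functions $F$ lie in one compact set, and the neighbourhood of $Z$ is fixed.

A \textbf{framed isotropic $k$-sphere} in $M$ is the germ along $\mathbb S^k$ of a contact embedding $e:J^1\mathbb S^k\times\mathbb C^{n-1-k}\to M$. We denote by $W_e$ the result of attaching a Weinstein $(k+1)$-handle to $W$ along $e$. The handle is subcritical if $k\leqslant n-2$.

Floer homology has rational coefficients unless stated otherwise, and it includes orbits in all free homotopy classes.

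\section{Automorphisms and symplectic homology}

\subsection{Transfer maps}
Symplectic homology is the direct limit
\[SH(W)=\varinjlim_a HF(\id,a)\]
of the finite-dimensional Floer homology groups of Hamiltonians of slope $a$. It splits as a direct sum of groups $SH(W;c)$ over the free homotopy classes $c$ of loops in $W$. We use the following known facts.

\begin{enumerate}[(F1)]
\item An open embedding $j:\hat W\to\hat W'$ with $j^\ast\lambda'-\lambda$ exact induces a transfer map $j^!:SH(W')\to SH(W)$. It is invariant under isotopies of such embeddings, and $(j'\circ j)^!=j^!\circ j'^!$. It maps $SH(W';c')$ into the sum of the groups $SH(W;c)$ with $j(c)=c'$. See \cite{Vit}, \cite[Section~7]{Sei} and \cite{CO}.
\item The transfer map $SH(W_e)\to SH(W)$ is an isomorphism if the handle is subcritical (\cite{Cie}, \cite[Section~6]{Sei}). It is also an isomorphism if $n\geqslant3$ and $e$ is a loose Legendrian sphere \cite{BEE,MS}.
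\item If $Q$ is a closed spin manifold, then $SH(D^\ast Q;c)$ is the homology of the component $c$ of the free loop space of $Q$ \cite{AS,Abo}. In particular, it is nonzero.
\item The K\"unneth formula holds for products of Liouville manifolds, compatibly with the splitting into free homotopy classes \cite{Oan}.
\item There is a contractible four-dimensional Weinstein domain $R$ with $SH(R)\neq0$, obtained from Ramanujam's surface (\cite{SS}, \cite[Section~5]{Sei}).
\end{enumerate}
By (F1), each $\phi\in\G(W)$ induces an automorphism $\phi^!$ of $SH(W)$ that depends only on its class in $\pi_0\G(W)$.

\subsection{Locally finite automorphisms}
\begin{definition}
A linear automorphism is \textbf{locally finite} if every vector lies in a finite-dimensional invariant subspace.
\end{definition}

\begin{lemma}\label{lem:lf}
Let $\phi\in\G(W)$. If $\Theta(\phi)$ is contact isotopic to the identity, then $\phi^!$ is locally finite.
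\end{lemma}
\begin{proof}
Lifting the contact isotopy, we obtain a path in $\G(W)$ from $\phi$ to some $\psi$ with $\Theta(\psi)=\id$. Then $\psi$ is compactly supported. After enlarging $W$ inside $\hat W$, we may assume that the support lies in the interior of $W$.

The map $\phi^!=\psi^!$ is then induced by the pull-back of Floer data $(H,J)\mapsto(H\circ\psi,\psi^\ast J)$. This operation does not change the slope. Hence $\psi^!$ preserves the image of $HF(\id,a)$ in $SH(W)$ for every admissible slope $a$. These images are finite-dimensional, and their union is $SH(W)$.
\end{proof}

\begin{definition}
Let $G$ be a group. A homomorphism $\rho:G\to\pi_0\G(W,Z)$ is \textbf{unbounded} if $\rho(g)^!$ fails to be locally finite for every $g\in G$ of infinite order.
\end{definition}

\subsection{Handle attachment}
In this subsection $W$ may be disconnected.

\begin{lemma}\label{lem:extend}
Let $e$ be a framed isotropic $k$-sphere with $e(\mathbb S^k)\subset Z$, and let $Z'\subset Z\setminus e(\mathbb S^k)$ be compact. Then there is a homomorphism
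\[\pi_0\G(W,Z)\to\pi_0\G(W_e,Z'),\qquad[\phi]\mapsto[\phi_e],\]
such that the transfer map $SH(W_e)\to SH(W)$ intertwines $\phi_e^!$ and $\phi^!$.
\end{lemma}
\begin{proof}
Let $K\subset\hat W_e$ be the unstable manifold of the new zero of the Liouville vector field. The Liouville flow extends the inclusion $W\subset W_e$ to a diffeomorphism $j:\hat W\to\hat W_e\setminus K$ that preserves $\lambda$. It also identifies $M\setminus e(\mathbb S^k)$ with the complement of the belt sphere in $\partial W_e$. This is how we regard $Z'$ as a subset of $\partial W_e$.

Suppose that a sequence $j(x_i)$ converges to a point of $K$. The backward trajectories of these points spend longer and longer near the zero, and leave the handle closer and closer to its stable manifold. Therefore $x_i=(y_i,r_i)$ for large $i$, with $r_i\to\infty$ and with $y_i$ approaching $e(\mathbb S^k)$.

An element $\phi\in\G(W,Z)$ is the identity on $U\times[r_0,\infty)$, for some neighbourhood $U$ of $Z$ and some $r_0$. It follows that $j\circ\phi\circ j^{-1}$ is the identity on the complement of $K$ in a neighbourhood of $K$. So it extends by the identity to a diffeomorphism $\phi_e$ of $\hat W_e$. The compactly supported primitive of $\phi^\ast\lambda-\lambda$ extends by zero, and hence $\phi_e\in\G(W_e,Z')$.

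This construction respects composition and isotopies. Since $\phi_e\circ j=j\circ\phi$, the last claim follows from (F1).
\end{proof}

\begin{corollary}\label{cor:unbounded}
Let $\rho:G\to\pi_0\G(W,Z)$ be unbounded. It induces an unbounded homomorphism on each of the following domains:
\begin{enumerate}[(a)]
\item $W_e$, where $e(\mathbb S^k)\subset Z$ and $e$ is either subcritical or a loose Legendrian sphere;
\item the boundary connected sum of $W$ with any Liouville domain $V$ of the same dimension, taken at a point of $Z$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:extend} and (F2). For (b), extend the automorphisms by the identity to $W\sqcup V$. This gives an unbounded homomorphism, since $SH(W\sqcup V)=SH(W)\oplus SH(V)$. Now apply (a) to the $1$-handle.
\end{proof}

\section{Fixing isotropic spheres}

\subsection{The acting group}
By Higman's theorem \cite{Hig}, every countable recursively presented group embeds in a finitely presented group. Moreover, there is a finitely presented group $U$ that contains all finitely presented groups. We fix such a $U$.

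\begin{lemma}\label{lem:G}
There are groups $U\ast\mathbb Z\subset G\subset\Gamma$ such that $G$ is acyclic, $G$ has no nontrivial finite quotient, and $\Gamma$ is finitely presented and perfect.
\end{lemma}
\begin{proof}
We use Berrick's binate tower \cite{Ber}. Put $G_0=U\ast\mathbb Z$, and define the HNN extensions
\[G_{i+1}=\langle\,G_i\times G_i,\ u_i\mid u_i(1,h)u_i^{-1}=(h,h)\text{ for all }h\in G_i\,\rangle.\]
Embed $G_i$ in $G_{i+1}$ as $G_i\times1$, and let $G$ be the union. For $h\in G_i$ we have
\begin{equation}\label{eq:binate}
(h,1)=[u_i,(1,h)].
\end{equation}
This says that $G$ is binate, and binate groups are acyclic \cite{Ber}.

Let $G\to F$ be a surjection onto a finite group. Some $G_i$ already surjects onto $F$. The subgroup $1\times G_i$ commutes with $G_i\times1$, so its image is central. By \eqref{eq:binate}, the image of $G_i$ is trivial. Thus $F$ is trivial.

The group $G$ is recursively presented, so it embeds in a finitely presented group. Every finitely presented group embeds in a finitely presented acyclic group \cite{BDH,BDM}, which we take as $\Gamma$.
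\end{proof}

From now on, $G$ and $\Gamma$ denote these groups.

\begin{lemma}\label{lem:split}
An extension $1\to A\to E\to G\to1$ splits if $A$ is central or polycyclic.
\end{lemma}
\begin{proof}
If $A$ is central, then the extension splits because $H^2(G;A)=0$.

For polycyclic $A$, we use induction on the derived length. The group $A/[A,A]$ is finitely generated and abelian, so its automorphism group is residually finite. Hence $G$ acts trivially on it, and $E/[A,A]$ is a central extension of $G$. Choose a splitting of this extension. The preimage in $E$ of its image is an extension of $G$ by $[A,A]$, which splits by the induction hypothesis.
\end{proof}

\subsection{Spaces of framed isotropic spheres}
Let $N$ be a contact manifold of dimension $2n-1$, not necessarily compact, and let $1\leqslant k\leqslant n-2$. Denote by $\E_k(N)$ the space of framed isotropic $k$-spheres in $N$. Let $\Fr(N)\to N$ be the bundle of conformally symplectic frames of the contact distribution. Its structure group retracts to $U(n-1)$.

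Along $\mathbb S^k$, the contact distribution of the model $J^1\mathbb S^k\times\mathbb C^{n-1-k}$ is $(T\mathbb S^k\otimes\mathbb C)\oplus\mathbb C^{n-1-k}$. This bundle is trivial because $k\leqslant n-2$. Fix a trivialization. Differentiation then defines a $\Cont(N)$-equivariant map
\begin{equation}\label{eq:deriv}
\E_k(N)\to\OP{Map}(\mathbb S^k,\Fr(N)).
\end{equation}

\begin{lemma}\label{lem:h}
The map \eqref{eq:deriv} induces a bijection on $\pi_0$ and an isomorphism on $\pi_1$ at every base point.
\end{lemma}
\begin{proof}
By the parametric neighbourhood theorem, we may replace a germ by the underlying isotropic embedding together with a framing of its conformal symplectic normal bundle. For isotropic immersions with such a framing, the analogue of \eqref{eq:deriv} is a weak homotopy equivalence. This is Gromov's parametric $h$-principle for isotropic immersions \cite{EM}.

Contact vector fields span the tangent space at every point, so general position arguments apply within the class of isotropic immersions. Since $2k+2<2n-1$, a generic family with at most two parameters has no double points. Thus the inclusion of embeddings into immersions is bijective on $\pi_0$ and $\pi_1$.
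\end{proof}

\begin{lemma}\label{lem:exist}
Assume that $TW$ is stably trivial as a complex vector bundle. Let $N\subset M$ be open, and let $1\leqslant k\leqslant n-2$. Then every map $\mathbb S^k\to N$ is homotopic in $N$ to a framed isotropic sphere $e$ for which $TW_e$ is stably trivial.
\end{lemma}
\begin{proof}
We have $TW|_M=\xi\oplus\mathbb C$. So the pull-back of $\xi$ to $\mathbb S^k$ is stably trivial, and hence trivial, because $k$ is in the stable range for $U(n-1)$. The map therefore lifts to $\Fr(N)$. By Lemma~\ref{lem:h}, every lift is realized up to homotopy by some $e$.

The obstruction to extending a given stable trivialization of $TW$ over the handle lies in $\pi_kU$. Changing the lift by an element of $\pi_kU(n-1)\cong\pi_kU$ changes the obstruction by that element, up to sign. So some lift makes it vanish.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $Z\subset M$ be a compact submanifold of codimension zero such that $M\setminus Z$ is simply connected. Let $e\in\E_k(M\setminus Z)$ with $2\leqslant k\leqslant n-2$. Then every homomorphism $\rho:G\to\pi_0\G(W,Z)$ lifts to a homomorphism
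\[G\to\pi_0\G(W,Z\cup e(\mathbb S^k)).\]
\end{proposition}
\begin{proof}
Write $\E=\E_k(M\setminus Z)$ and $\Fr=\Fr(M\setminus Z)$. The group $\G(W,Z)$ acts on $\E$ through $\Theta$, and the stabilizer of the germ $e$ is $\G(W,Z\cup e(\mathbb S^k))$.

A compact family of paths in $\E$ is induced by a family of contact isotopies supported in $M\setminus Z$, and this family lifts to $\G(W,Z)$. The orbit map therefore has the homotopy lifting property. We obtain the exact sequence
\begin{equation}\label{eq:orbit}
\pi_1(\E,e)\to\pi_0\G(W,Z\cup e(\mathbb S^k))\to\pi_0\G(W,Z)\to\pi_0\E.
\end{equation}

The space $\Fr$ is connected and has the homotopy type of a finite complex. Since $M\setminus Z$ is simply connected, $\pi_1\Fr$ is a quotient of $\pi_1U(n-1)=\mathbb Z$. Its elements come from the action of the structure group on $\Fr$, so they act trivially on all homotopy groups. By Serre's theorem, the homotopy groups of $\Fr$ are finitely generated and abelian.

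Lemma~\ref{lem:h} now identifies $\pi_0\E$ with $\pi_k\Fr$. Under this identification, $G$ acts by group automorphisms. The group $\OP{Aut}(\pi_k\Fr)$ is residually finite, so this action is trivial. In particular, $G$ fixes the component of $e$. By \eqref{eq:orbit}, the image of $\rho$ lies in the image of $\pi_0\G(W,Z\cup e(\mathbb S^k))$.

Pulling back \eqref{eq:orbit} along $\rho$, we get an extension of $G$ by a quotient of $\pi_1(\E,e)$. Lemma~\ref{lem:h} and evaluation at a point of $\mathbb S^k$ give an exact sequence
\[\pi_{k+1}\Fr\to\pi_1(\E,e)\to\pi_1\Fr.\]
Hence $\pi_1(\E,e)$ is polycyclic. By Lemma~\ref{lem:split} the extension splits, and a splitting gives the required lift.
\end{proof}

A lift acts on $SH(W)$ in the same way as $\rho$. In particular, any lift of an unbounded homomorphism is unbounded.

\section{Applications to the isotopy problem}

\subsection{An action on a cotangent bundle}
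Fix $q\geqslant4$. Let $Y\subset\mathbb R^{q+1}$ be a finite $2$-complex with fundamental group $\Gamma$, and let $Q'$ be the boundary of a smooth regular neighbourhood of $Y$. Then $Q'$ is a closed stably parallelizable $q$-manifold with $\pi_1Q'=\Gamma$. Alexander duality gives
\[H_k(Q';\mathbb Z)\cong H_k(Y;\mathbb Z)\oplus H^{q-k}(Y;\mathbb Z),\qquad0<k<q.\]
Since $\Gamma$ is perfect, these groups are free, and they vanish for $k=1$ and $k=q-1$. The same holds for
\[Q:=Q'\#Q'\#Q',\qquad\pi_1Q=\Gamma_1\ast\Gamma_2\ast\Gamma_3,\]
where each $\Gamma_i$ is a copy of $\Gamma$. We regard $G$ as a subgroup of $\Gamma_1$.

Let $Q_1$ be the connected sum of the first two copies of $Q'$. Let $B\subset Q_1$ be the ball at which the third copy is attached. Choose disjoint embedded circles in $Q$ whose classes normally generate $\pi_1Q$, each lying either in $Q_1\setminus B$ or in the third summand. Let $C$ be their union, and let $T$ be a thin closed tubular neighbourhood of $C$.

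\begin{lemma}\label{lem:slide}
There is a homomorphism $G\to\pi_0\Diff_c(Q\setminus T)$ and a free homotopy class $c$ of loops in $Q$ such that $c$ has an infinite orbit under every $g\in G$ of infinite order.
\end{lemma}
\begin{proof}
We slide the third summand around $Q_1$. Put $P=Q_1\setminus T$. The circles have codimension at least three, so $\pi_1P=\Gamma_1\ast\Gamma_2$.

The space $\OP{Emb}^+(B,P)$ of orientation-preserving embeddings is homotopy equivalent to the oriented frame bundle of $P$. Its fundamental group is therefore a central extension of $\pi_1P$. By Lemma~\ref{lem:split}, the inclusion $G\subset\pi_1P$ lifts to this extension. Isotopy extension gives a homomorphism
\[\pi_1\OP{Emb}^+(B,P)\to\pi_0\Diff_c(P\setminus B).\]
Extending diffeomorphisms by the identity, we obtain $G\to\pi_0\Diff_c(Q\setminus T)$.

Place the base point on $\partial B$. With a suitable convention for composing loops, $g$ acts on $\Gamma_1\ast\Gamma_2$ by conjugation by $g$, and it acts trivially on $\Gamma_3$. Choose nontrivial elements $a\in\Gamma_2$ and $t\in\Gamma_3$, and let $c$ be the conjugacy class of $at$. Then $g^m$ sends $c$ to the class of $g^mag^{-m}t$. If $g$ has infinite order, then these are pairwise non-conjugate in the free product for $m\in\mathbb Z$.
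\end{proof}

We consider two cases, where $R$ is the domain from (F5):
\begin{align*}
\text{(A)}&\qquad\hat W_0=T^\ast Q,&n&=q\geqslant4,\\
\text{(B)}&\qquad\hat W_0=T^\ast Q\times\hat R,&n&=q+2\geqslant6.
\end{align*}
In both cases $W_0$ is a Weinstein domain that is homotopy equivalent to $Q$ and has stably trivial complex tangent bundle.

The part of $\hat W_0$ that lies over the interior of $T$ is invariant under the Liouville flow. Let $O\subset\partial W_0$ be the corresponding open subset of the boundary. Every component of $C$ is freely homotopic in $W_0$ to a loop in $O$.

\begin{proposition}\label{prop:start}
For every compact set $Z_0\subset O$ there is an unbounded homomorphism $G\to\pi_0\G(W_0,Z_0)$.
\end{proposition}
\begin{proof}
Take the cotangent lifts of the diffeomorphisms and isotopies from Lemma~\ref{lem:slide}. In case (B), multiply them by the identity of $\hat R$. These maps preserve $\lambda$, and their boundary maps are the identity on $O$. This defines the homomorphism.

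By (F3), (F4) and (F5), there is a nonzero $x\in SH(W_0;c)$. Let $\phi$ represent an element of infinite order. By (F1) and Lemma~\ref{lem:slide}, the nonzero vectors $(\phi^!)^mx$ lie in pairwise different summands of $SH(W_0)$. They are linearly independent, so $\phi^!$ is not locally finite.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use case (A) for the first assertion and case (B) for the last one. In case (A), let $\Lambda\subset O$ be the unit cotangent sphere over a point in the interior of $T\setminus C$, and let $Z\subset O$ be a thin closed tubular neighbourhood of $\Lambda$. In case (B), let $Z\subset O$ be a small closed ball. Homology has integer coefficients in this proof.

\smallskip\noindent\emph{Step 1. Killing the fundamental group.}
By Lemma~\ref{lem:exist}, there are disjoint framed isotropic circles in $O\setminus Z$ that represent the components of $C$, such that attaching $2$-handles along them keeps the tangent bundle stably trivial. Let $W_1$ be the resulting domain. Apply Proposition~\ref{prop:start} to the union of $Z$ and these circles, and then apply Corollary~\ref{cor:unbounded} to each handle. This gives an unbounded homomorphism $G\to\pi_0\G(W_1,Z)$.

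The domain $W_1$ is simply connected, and $H_k(W_1)=H_k(Q)$ for $k\geqslant3$. The group $H_2(W_1)$ is an extension of a free abelian group by $H_2(Q)$. Thus all homology groups of $W_1$ are free.

\smallskip\noindent\emph{Step 2. Killing the subcritical homology.}
Suppose we have a simply connected Weinstein domain $W'$, with free homology and stably trivial tangent bundle, together with an unbounded homomorphism $G\to\pi_0\G(W',Z)$. Let $k\geqslant2$ be the least positive degree with $H_k(W')\neq0$, and assume that $k\leqslant n-2$.

The pair $(W',\partial W')$ is $(n-1)$-connected because $W'$ is Weinstein. The pair $(\partial W',\partial W'\setminus Z)$ is $(n-1)$-connected by general position. Hence $\partial W'\setminus Z$ is simply connected. By the Hurewicz theorem, a primitive element of $H_k(W')$ is represented by a map $\mathbb S^k\to\partial W'\setminus Z$. Lemma~\ref{lem:exist} turns this map into a framed isotropic sphere $e$ with $TW'_e$ stably trivial.

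By Proposition~\ref{prop:lift} and Corollary~\ref{cor:unbounded}, we get an unbounded homomorphism $G\to\pi_0\G(W'_e,Z)$. The handle lowers the rank of $H_k$ by one, keeps this group free, and does not change the other homology groups.

Starting with $W_1$ and repeating this finitely many times, we arrive at a simply connected Weinstein domain $W_2$ with an unbounded homomorphism $G\to\pi_0\G(W_2,Z)$. It satisfies $H_k(W_2)=0$ for $0<k\leqslant n-2$, and $H_k(W_2)=H_k(Q)$ for $k\geqslant n-1$.

In case (B) we have $\dim Q=n-2$, so $W_2$ is contractible. Its boundary is simply connected, so $W_2$ is diffeomorphic to the ball by the $h$-cobordism theorem. We put $W=W_2$ in this case.

\smallskip\noindent\emph{Step 3. Making the boundary a sphere in case (A).}
Here $H_{n-1}(W_2)=0$, and $H_n(W_2)$ is generated by the class $\alpha$ of the zero section. The sphere $\Lambda$ bounds a cotangent fibre, which meets the zero section once.

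Attach a handle along a loose Legendrian sphere $\Lambda'$ in the interior of $Z$, obtained by stabilizing $\Lambda$ \cite[Chapter~7]{CE}. Call the result $W_3$. The core of the handle and the cotangent fibre determine a class $\beta$ such that $\alpha,\beta$ is a basis of $H_n(W_3)$ and $\alpha\cdot\beta=\pm1$.

If $n$ is odd, then $\beta\cdot\beta=0$. Suppose that $n$ is even. A handle attached along $\Lambda$ itself would give a Lagrangian sphere, with $\beta\cdot\beta=\pm2$. Stabilization along a domain of Euler characteristic $\chi$ changes this number by $\pm2\chi$, and $\chi$ can be any integer because $n>2$; see \cite[Chapter~7]{CE} and \cite{Mur}. So we can again arrange that $\beta\cdot\beta=0$.

The intersection form of $W_3$ is therefore unimodular, and $\partial W_3$ is a homotopy sphere. The group of homotopy $(2n-1)$-spheres is finite \cite{KM}. Hence the boundary connected sum $W$ of a suitable number of copies of $W_3$ has boundary diffeomorphic to $\mathbb S^{2n-1}$. We attach the extra copies to the first one at a point of $Z\setminus\Lambda'$. Both parts of Corollary~\ref{cor:unbounded} apply, and they give an unbounded homomorphism $G\to\pi_0\G(W)$.

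\smallskip\noindent\emph{Step 4. Injectivity.}
In both cases we now have an unbounded homomorphism $\rho:G\to\pi_0\G(W)$. By Lemma~\ref{lem:lf}, the kernel of $\Theta\circ\rho$ contains no element of infinite order. Suppose that it contains a nontrivial $u\in U$. Let $z$ generate the second factor of $U\ast\mathbb Z\subset G$. The kernel is normal, so it contains the commutator $[u,z]$, which has infinite order. This is a contradiction.

Thus $\Theta\circ\rho$ is injective on $U$. The group $U$ contains every finitely presented group $H$.

\smallskip\noindent\emph{Step 5. Formal triviality.}
For a space $\mathcal S$ on which $\Diff(M)$ acts by pull-back, and a point $s\in\mathcal S$, let $\Pi(\mathcal S,s)$ be the set of homotopy classes of pairs $(f,\gamma)$. Here $f\in\Diff(M)$, and $\gamma$ is a path from $s$ to $f^\ast s$. This set is a group, with product
\begin{equation}\label{eq:product}
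(f,\gamma)(g,\delta)=(f\circ g,\ \delta\text{ followed by }g^\ast\gamma).
\end{equation}
There is an exact sequence $\pi_1(\mathcal S,s)\to\Pi(\mathcal S,s)\to\pi_0\Diff(M)$.

Let $\mathcal S$ be the space of almost contact structures on $M$, and let $s$ be the one defined by $\xi$. A contact mapping class is formally trivial precisely when its image in $\Pi(\mathcal S,s)$ is trivial.

The group $\pi_0\Diff(\mathbb S^{2n-1})$ is finite \cite{Cerf,KM}. The component of $s$ is a component of the space of sections of a bundle over $\mathbb S^{2n-1}$ with the simply connected fibre $SO(2n-1)/U(n-1)$. So $\pi_1(\mathcal S,s)$ is a quotient of $\pi_{2n}$ of this fibre, and in particular it is abelian. Since $G$ is perfect and has no nontrivial finite quotient, every homomorphism $G\to\Pi(\mathcal S,s)$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wild}]
For (a), take $H$ to be a finitely presented group with unsolvable word problem.

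For (b), note that $\mathbb Q$ is recursively presented and not residually finite. The first Grigorchuk group is a finitely generated, recursively presented, infinite torsion group, so it violates the Tits alternative. Both groups embed in $U$.

For (c), let $\Xi$ be the space of contact structures on $M$. Gray stability gives an exact sequence
\[\pi_1\Diff(M)\to\pi_1(\Xi,\xi)\to\pi_0\Cont(M,\xi)\to\pi_0\Diff(M).\]
The first map is induced by an orbit map, so its image is central. By Step~5 above, $\Theta\circ\rho$ maps $G$ into the kernel of the last map. By Lemma~\ref{lem:split}, it lifts to $\pi_1(\Xi,\xi)$. The lift is injective on $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
Take the ball $W$ and the unbounded homomorphism $G\to\pi_0\G(W,Z)$ from case (B). Form the boundary connected sum of $W$ and $V$ at an interior point of $Z$. It is diffeomorphic to $V$, with a homotopic almost symplectic structure. By Corollary~\ref{cor:unbounded} and the argument of Step~4, the group $U$ embeds in the contact mapping class group of its boundary.

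All the contactomorphisms and isotopies that define this action of $G$ are supported in the open ball $\partial W\setminus Z$. So the homomorphism $G\to\pi_0\Diff(\partial V)$ factors through the finite group $\pi_0\Diff_c(\mathbb R^{2n-1})$. It is therefore trivial.
\end{proof}

\section{The converse and further questions}

\subsection{Recursive presentations}
We now show that a contact isotopy, if it exists, can be found by an algorithm. The use of semi-algebraic approximation and Tarski's theorem for such a purpose is standard in differential topology; compare \cite{NW}.

\begin{proposition}\label{prop:re}
For every closed contact manifold $(N,\zeta)$, each finitely generated subgroup of $\pi_0\Cont(N,\zeta)$ is recursively presented.
\end{proposition}
\begin{proof}
Call a set, a map or a differential form \textbf{definable} if it is semi-algebraic and can be described by polynomials with rational coefficients. By Tarski's theorem, an algorithm decides the truth of any first-order statement about definable objects \cite{BCR}.

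\smallskip\noindent\emph{Step 1. A definable model.}
Embed $N$ in some $\mathbb R^d$, with nearest-point retraction $p$. Choose a finite union $K$ of rational closed balls that lies in a tubular neighbourhood of $N$ and contains $N$ in its interior. For $x\in K$, let $A(x)$ be the orthogonal projection to the normal space at $p(x)$, and let $v(x)=x-p(x)$.

Approximate $A$ and $v$ in $C^1$ by polynomial maps $A'$ and $v'$ with rational coefficients, where $A'$ takes values in symmetric matrices. Let $P(x)$ be the spectral projection of $A'(x)$ for the eigenvalues greater than $1/2$. By transversality,
\[\{x\in K\mid P(x)v'(x)=0\}\]
is a smooth submanifold diffeomorphic to $N$. It is definable, so we may assume that $N$ itself is definable. Then $p$ is smooth and definable near $N$.

Maps $N\to N$ of the form $p\circ h$, with $h$ a polynomial map with rational coefficients, are $C^\infty$-dense among smooth maps. We call them \textbf{rational} maps. Polynomial $1$-forms with rational coefficients are $C^\infty$-dense among $1$-forms. By Gray stability, we may assume that $\zeta=\ker\alpha$ for such a form $\alpha$.

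\smallskip\noindent\emph{Step 2. Encoding words.}
Let $\mathcal C$ be the space of contact forms on $N$. It is an open subset of the locally convex space of $1$-forms. Send a contactomorphism $f$ to the pair consisting of $f$ and the straight segment from $\alpha$ to $f^\ast\alpha$. By the parametric Gray theorem, this defines an isomorphism
\[\pi_0\Cont(N,\zeta)\cong\Pi(\mathcal C,\alpha).\]

Choose contactomorphisms $f_1,\dots,f_r$ that generate the given subgroup as a monoid. Approximate each $f_i$ by a rational diffeomorphism $f_i'$. If the approximation is close enough, then the segment from $\alpha$ to $(f_i')^\ast\alpha$ lies in $\mathcal C$. Together with $f_i'$, this segment represents the class of $f_i$.

Using \eqref{eq:product}, we can compute a representative $(f_w,\gamma_w)$ of any word $w$ in these generators. Here $f_w$ is a definable diffeomorphism, and $\gamma_w$ is a polygonal path in $\mathcal C$ with definable vertices. The word is trivial if, and only if, there is a smooth isotopy $h_t$ from $\id$ to $f_w$ such that $\gamma_w$ is homotopic in $\mathcal C$, relative to the endpoints, to $t\mapsto h_t^\ast\alpha$.

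\smallskip\noindent\emph{Step 3. Certificates.}
A \textbf{certificate} for $w$ consists of the following data.
\begin{enumerate}[(1)]
\item Maps $h_0=\id,h_1,\dots,h_m=f_w$, where $h_j$ is rational for $0<j<m$. For all $j<m$ and $t,u\in[0,1]$, we require that
\[h_{j,t}:=p\circ\big((1-t)h_j+th_{j+1}\big)\]
is defined and is a diffeomorphism, and that $(1-u)h_j^\ast\alpha+u\,h_{j,t}^\ast\alpha$ is a contact form.
\item A map from a triangulated disc to $\mathcal C$ that is affine on each simplex. It sends the interior vertices to polynomial forms with rational coefficients. Its boundary is $\gamma_w$ followed by the reverse of the polygon $h_0^\ast\alpha,\dots,h_m^\ast\alpha$, with the edges subdivided at rational points.
\end{enumerate}
The candidates for a certificate can be listed effectively. All requirements on a candidate are first-order statements about definable objects, so they can be checked.

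Suppose that $w$ has a certificate. The maps $h_{j,t}$ form an isotopy from $\id$ to $f_w$. By the last condition in (1), the corresponding path of pulled-back forms is homotopic to the polygon $h_0^\ast\alpha,\dots,h_m^\ast\alpha$. By (2), this polygon is homotopic to $\gamma_w$. So $w$ is trivial.

Conversely, suppose that $w$ is trivial, and take an isotopy as in Step~2. Subdivide it finely, and approximate the intermediate maps by rational ones. This gives (1), with a polygon that is homotopic to $\gamma_w$ in $\mathcal C$. Since $\mathcal C$ is open in a locally convex space, the homotopy can be made piecewise affine on a fine triangulation. Its interior vertices can then be moved to nearby polynomial forms with rational coefficients. This gives (2).

Searching through all pairs consisting of a word and a candidate, we list exactly the trivial words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
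Proposition~\ref{prop:re} shows that (i) implies (ii). If (ii) holds, then $H$ embeds in a finitely presented group by Higman's theorem, and Theorem~\ref{thm:main} gives (iii). Clearly (iii) implies (i).
\end{proof}

\subsection{Questions}\label{sec:questions}
Theorem~\ref{thm:main} fails for $n=2$. The only Stein fillable contact structure on $\mathbb S^3$ is the standard one, and its group of contactomorphisms is connected \cite{Eli}. We do not know what happens on $\mathbb S^5$. Our construction needs a closed manifold $Q$ with a prescribed fundamental group, which forces $\dim Q\geqslant4$. We also do not know whether the filling can be a ball when $n=4$ or $n=5$.

The main question left open is whether the remaining mapping class group in \eqref{eq:BG}, the compactly supported one, can contain every finitely presented group. No nontrivial class in $\rho(H)$ has a compactly supported representative, since $\Theta\circ\rho$ is injective. The following remark shows that the action on symplectic homology cannot detect such an embedding.

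\begin{remark}
By the proof of Lemma~\ref{lem:lf}, the group $\pi_0\Symp_c(W)$ preserves the image of every $HF(\id,a)$ in $SH(W)$. With coefficients in $\mathbb Z_2$, these images are finite sets. The image of $\pi_0\Symp_c(W)$ in the automorphism group of $SH(W;\mathbb Z_2)$ is therefore residually finite, for every Liouville domain $W$.
\end{remark}

\end{document}
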